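\documentclass[11pt]{amsart}
\usepackage{fullpage,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\geo}{geo}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tr}{^{\mathsf t}}
\newcommand{\epsi}{\varepsilon}

\begin{document}
\title{Quantitative surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Given a Riemannian $n$-sphere of bounded local geometry and volume $V$, how
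  large is the smallest disk of bounded local geometry that it bounds?  We show
  that for $n \geq 4$ a disk of volume $e^{CV}$ always exists, and that for
  $n=8j-1$ exponential volume can be necessary.

  The upper bound comes from a general theorem: simply connected surgery can be
  done at polynomial cost.  If a normal map of size $P$ in dimension at least
  $5$ has vanishing surgery obstruction, then it is normally cobordant to a
  homotopy equivalence by a cobordism of complexity at most $P^C$.  No bound is
  assumed on how hard it is to contract loops in the target.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

High-dimensional manifolds are usually constructed in two stages.  Homotopy
theory and transversality produce a manifold in the right cobordism class, and
surgery then gives it the right homotopy type.  Neither stage says how large the
result is.  For the first stage, following questions of Gromov \cite{GrPC},
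Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} showed that the cost is
polynomial.  This paper is about the second.

We measure size as they do.  Write $\geo(M) \leq \beta$ if the compact
Riemannian manifold $M$ has sectional curvature between $-\beta^2$ and
$\beta^2$, is a product within distance $1/\beta$ of its boundary, and has
injectivity radius at least $1/\beta$ elsewhere.  The \emph{complexity} of a
smooth manifold is the infimal volume of a metric with $\geo \leq 1$.

There is reason to expect surgery to be expensive.  For $n \geq 5$ no algorithm
recognizes the $n$-sphere.  As a result, a metric on $S^n$ with $\geo \leq 1$
can be uncomputably far from the round metric in terms of its volume; see
\cite{Nab}.  A natural test is therefore to ask for a null-cobordism of such a
sphere which is a \emph{disk}.  Gromov sketched a linear filling of $2$-spheres
\cite[\S5$\frac57$]{GrPC}.  Manin and Weinberger \cite[\S2]{MW}, working with
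triangulations, proved a quadratic lower bound in dimensions $8j-1$.  They noted
that they had no upper bound in any dimension above two, and posed the problem
of finding one.  We show that the answer is exponential.

\begin{thmA} \label{disk}
  For each $n \geq 4$ there are constants $\beta$ and $C$ such that every
  Riemannian $S^n$ with $\geo \leq 1$ and volume $V$ is isometric to the
  boundary of a disk $D$ with
  $$\geo(D) \leq \beta \qquad\text{and}\qquad \vol D \leq e^{CV}.$$
  If $n=8j-1$, there are such spheres, with $V \to \infty$, for which every
  filling disk with $\geo \leq \beta$ has volume at least $e^{cV}$, where
  $c=c(n)>0$.
\end{thmA}

We actually bound the volume by a polynomial in $V$ and a coisoperimetric
constant for differential forms on the sphere (Theorem \ref{thm:Phi}).  The
exponential comes entirely from that constant.  The lower bound also holds for
parallelizable fillings, and it shows that the complexity of a smooth manifold
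can be exponential in the number of simplices needed to triangulate it.

\subsection{Surgery at polynomial cost}

Let $(X,\partial X)$ be an $n$-dimensional Poincar\'e pair with $X$ simply
connected.  By a \emph{normal map} we mean a degree one map
$f:(W,\partial W) \to (X,\partial X)$ from a compact smooth $n$-manifold, which
is a homotopy equivalence on the boundary, together with a bundle $\xi$ over $X$
of rank $k>n+1$ and an isomorphism $b:TW \oplus \RR^{k-n} \to f^*\xi$.  We take
$\xi$ to be pulled back from the Grassmannian $\Gr$ of oriented $k$-planes in
$\RR^{2k}$.  The normal map has \emph{size at most $P$}, where $P \geq 2$, if
\begin{itemize}
\item $W$ has a metric with $\geo \leq 1$ and volume at most $P$;
\item $X$ is an $n$-dimensional simplicial complex with at most $P$ simplices,
  each with the standard metric;
\item $f$, $b$ and the map $X \to \Gr$ are $P$-Lipschitz.
\end{itemize}
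Our main result is a quantitative form of the fundamental theorem of simply
connected surgery, due to Kervaire--Milnor, Browder, Novikov and Wall
\cite{KM,Bro,Wall}.

\begin{thmA} \label{surgery}
  Let $n \geq 5$, and let $f:W \to X$ be a normal map of size at most $P$ whose
  surgery obstruction vanishes.  Then $f$ is normally cobordant rel boundary to
  a homotopy equivalence $W' \to X$, in such a way that $W'$ and the cobordism
  both have complexity at most $P^{C(n,k)}$.
\end{thmA}

Three things prevent us from just tracing constants through the usual proof.
\begin{enumerate}
\item That proof contracts loops in $X$, and no computable function of $P$
  bounds the area needed to do so.
\item It kills homology classes one at a time.  Each surgery may raise the size
  to a power, and the number of surgeries grows with $P$.
\item In the middle dimension, the classes to be killed solve a Diophantine
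  problem.  Their coefficients may be exponentially large, and so may the
  spheres representing them.
\end{enumerate}
We get around (2) by arranging the proof in a bounded number of rounds, each
consisting of many simultaneous surgeries.  Problems (1) and (3) turn out to have
the same solution, which we now describe.

\subsection{Arithmetic with handles}

Suppose we want to kill the class $2^dx_0$ in a cell complex, where $x_0$ is
carried by a small sphere.  A single cell would have volume about $2^d$.  It is
much cheaper to add spheres $x_1,\ldots,x_d$, impose the relations
$x_i=2x_{i-1}$, and kill $x_d$.  This uses $O(d)$ small cells.  Thus a large
coefficient is harmless as long as it has few digits.

In a manifold there is a further constraint: the spheres on which we do surgery
must be disjoint.  Suppose that two large classes have intersection number zero.
Once they are written in binary, this becomes a cancellation between digits of
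different weights, and we need to turn it into a cancellation between small
spheres.  What makes this possible is carrying.  If an integer polynomial
$\psi(u)$ vanishes at $u=2$, then the coefficients of $\psi(u)/(u-2)$ are no
larger than those of $\psi$.  These coefficients tell us how to correct our
spheres using the classes dual to the $x_i$.

\subsection{Outline of the proofs}

Section \ref{S:prelim} collects polynomial versions of the basic tools of
differential topology.  Section \ref{S:arith} is pure algebra.  It shows that the
problems arising in the middle dimension have solutions with few digits, and then
that after stabilization they have solutions with small entries.  We prove
Theorem \ref{surgery} in Section \ref{S:surgery}.  The lower bound in Theorem
\ref{disk} is proved in Section \ref{S:example} and the upper bound in Section
\ref{S:disk}.  There we use surgery to build a contractible filling, and quote
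the $h$-cobordism theorem to see that it is a disk.  We never construct a
diffeomorphism to the standard disk, which is why there is no conflict with
undecidability.

\subsection{Sources and limitations}

The qualitative surgery theory follows Wall \cite[Ch.~1, 5, 6]{Wall}.  The framed
filling in Section \ref{S:disk} is built by the method of \cite{CDMW}, with
homotopies supplied by Manin \cite{Man}.  The idea of bounding filling disks from
below by a Pontryagin number is due to Manin and Weinberger \cite{MW}; what is new
is the exponential example.  Encoding large coefficients by repeated doubling is
a standard device in computational topology.  Freedman and Hastings \cite{FH}
also pass from sparse integer matrices to manifolds of bounded geometry, for a
different purpose.

We do not settle Gromov's conjecture that arbitrary null-cobordisms can be chosen
to have linear volume.  We also do not treat $S^3$, and we do not know whether
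Theorem \ref{disk} is sharp when $n \neq 8j-1$.

\section{Preliminaries} \label{S:prelim}

In this section, we set up a language for polynomial bounds and check that
general position can be achieved within it.

\subsection{Moderate objects}

Throughout, $P \geq 2$ is a parameter and all dimensions are fixed.

\begin{defn}
  A quantity is \emph{moderate} if its absolute value is at most $P^C$.  A
  positive quantity is \emph{not small} if its reciprocal is moderate.  An
  integer, vector or matrix is \emph{short} if it takes a moderate number of
  binary digits to write down.
\end{defn}

In every statement, the exponents in the conclusion depend only on the dimensions
and on the exponents in the hypotheses.  We may therefore perform moderately many
constructions at once, but only boundedly many in succession.

A closed Riemannian manifold is moderate if its volume and all covariant
derivatives of its curvature are moderate and its injectivity radius is not
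small.  (Exponents may depend on the order of the derivative.)  A manifold with
boundary is moderate if it has a collar whose width is not small and its double
is moderate.  A simplicial complex is moderate if it has moderately many
simplices.  A map is moderate if its Lipschitz constant is; for smooth maps we
require this of all derivatives.  A moderate diffeomorphism must have a moderate
inverse, and a moderate embedding must have a moderate tubular neighborhood.  A
space is \emph{moderately simply connected} if it is connected and every moderate
loop in it bounds a moderate disk.

We use the following facts freely.
\begin{enumerate}[label=(F\arabic*)]
\item \label{F:calc} The estimates in the inverse function theorem, and for
  partitions of unity, mollification and orthogonalization, are polynomial.  So
  moderate Lipschitz maps can be moderately smoothed, and moderate manifolds glued
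  by moderate diffeomorphisms are moderate.  Parallel transport for an orthogonal
  connection is also moderate: if $U'=AU$ with $A$ skew, then
  $\lVert\partial U\rVert \leq \int\lVert\partial A\rVert$ for the derivative in
  any parameter, and similarly for higher derivatives.  In particular, a moderate
  bundle over a disk has a moderate trivialization.
\item \label{F:straight} Suppose a moderate submanifold is tangent to a linear
  subspace along a point or segment in a moderate chart.  By cutting off its
  graphing function at distance $\delta$, we can make it agree with the subspace
  near that set.  This moves it by at most $P^C\delta$ in $C^1$.  We call this
  \emph{straightening}.
\item \label{F:tri} A moderate manifold embeds moderately in a Euclidean space of
  bounded dimension, by the construction of \cite[\S6]{CDMW}, and is moderately
  bilipschitz to a moderate complex \cite{BDG,Bow}.  A moderate map of complexes
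  has a simplicial approximation on a moderate subdivision \cite[\S2]{CDMW}.
  Hence attaching moderately many cells to a moderate complex along moderate maps
  gives a moderate complex, up to moderate homotopy equivalence.
\item \label{F:null} Let $Y$ be a fixed simply connected compact manifold.  Then a
  nullhomotopic $\Lambda$-Lipschitz map $S^j \to Y$ has a
  $C(j,Y)(\Lambda+1)^2$-Lipschitz nullhomotopy \cite[\S5.2]{Man}.
\end{enumerate}

\begin{lem} \label{lem:metric}
  \begin{enumerate}[label=(\roman*)]
  \item If $\geo(M,g) \leq 1$ and $\vol M \leq P$, then $M$ has a moderate metric
    $g'$ with bounded curvature such that $g'$ is boundedly bilipschitz to $g$ and
    $\nabla^{g'}-\nabla^g$ is bounded.
  \item A moderate manifold has moderate complexity.
  \item If its boundary is moderately diffeomorphic to $(M,g')$, then it has a
    metric of moderate volume with $\geo \leq \beta(n)$ and boundary $(M,g)$.
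  \end{enumerate}
\end{lem}
\begin{proof}
  Part (i) is the smoothing theorem \cite[Thm.~1.12]{CFG}, which is natural under
  isometries and so can be applied to the double of $M$.  For (ii), rescale by a
  moderate factor $R$.

  For (iii), first interpolate in the collar so that the boundary metric is $g'$,
  then rescale by $R$.  Attach a cylinder of length $R$ with metric
  $dt^2+\rho(t)^2g'$, where $\rho$ decreases from $R$ to $1$ with bounded
  derivatives.  Finally, attach a cylinder of bounded length with metric
  $dt^2+(1-\chi(t))g'+\chi(t)g$.  In normal coordinates for $g'$, the metric $g$
  is bounded in $C^1$.  The curvature $R_{ijkl}$ is linear in the second
  derivatives of the metric, up to terms involving only first derivatives.  So
  this last cylinder has bounded curvature.  It is not collapsed, so its
  injectivity radius is bounded below.
\end{proof}

\subsection{General position}

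\begin{lem} \label{lem:gp}
  Let $u:K^d \to M^n$ be a moderate smooth map and suppose $\delta$ is not small.
  Then there is a moderate map $u'$, $\delta$-close to $u$ in $C^1$, with the
  following properties.
  \begin{enumerate}[label=(\roman*)]
  \item If $2d<n$, it is a moderate embedding.
  \item If $2d=n$, it is locally a moderate embedding.  Moreover, for some $C$,
    no three sheets come within $P^{-C}$ of each other, and two sheets which do
    are transverse at an angle which is not small.
  \item Its distance from the image of a given moderate map of a manifold of
    dimension less than $n-d$ is not small.
  \item Near the preimage of a given point, $du'$ is surjective and its singular
    values are not small.
  \end{enumerate}
  If the desired properties already hold on the $\delta$-neighborhood of a closed
  set, we can take $u'=u$ on that set.
\end{lem}
\begin{proof}
  Embed $K$ and $M$ moderately in $\RR^N$, and let $\pi$ be the normal projection
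  to $M$.  Put $u'=\pi \circ (u+a)$.  Here $a$ is a polynomial map of degree $5$
  whose coefficients are chosen uniformly from an interval of length $P^{-C}$,
  multiplied by a cutoff function in the relative case.  By Hermite interpolation,
  the $1$-jets of $u'$ at $i \leq 3$ points, whose mutual distances are not small,
  have a joint distribution with moderate density.

  Each event we want to exclude says that the jets at some $i$ points lie in a
  set of codimension greater than $id$; these are the usual dimension counts.  For
  fixed points, the probability of coming within $P^C\eta$ of that set is at most
  $P^{C'}\eta^{id+1}$.  An $\eta$-net in $K^i$ has at most $P^C\eta^{-id}$ points.
  So if $\eta$ is a suitable negative power of $P$, then with positive
  probability the jets stay $\eta$-far from the bad set everywhere.

  In (i) and (ii), we do this first with $i=1$.  The resulting map, and every
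  sufficiently small perturbation of it, embeds balls whose radius is not small.
  We then perturb again to deal with pairs and triples of points which are at
  least this far apart.
\end{proof}

In case (ii), the inverse function theorem shows that there are moderately many
double points, that their mutual distances are not small, and that sheets come
close to each other only near them.

\section{Arithmetic with small matrices} \label{S:arith}

The goal of this section is to solve the algebraic problems of middle-dimensional
surgery using only moderate integers.  By \cite{KB}, a short integer matrix can be
put in Smith normal form by short invertible matrices.  So kernels and images of
short matrices have short bases, and a short linear system which is solvable over
$\ZZ$ has a short solution.

For $\epsi=\pm1$, an \emph{$\epsi$-quadratic form} on $\ZZ^r$ is an integer
matrix $Q$, taken modulo matrices of the form $S-\epsi S\tr$.  It has a bilinear
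form $\lambda=Q+\epsi Q\tr$ and a quadratic function $\mu(x)=x\tr Qx$, with values
in $\ZZ/(1-\epsi)$.  The \emph{hyperbolic form} $H(U)$ on $U \oplus U$, where
$U=\ZZ^t$, is given by $(u,u') \mapsto u\tr u'$.  A \emph{Lagrangian} is a direct
summand of half rank on which $\lambda$ and $\mu$ vanish.

\begin{lem} \label{lem:short}
  A short $\epsi$-quadratic form on $\ZZ^\rho$ which is isomorphic to a
  hyperbolic form has a Lagrangian with a short basis.
\end{lem}
\begin{proof}
  First ignore $\mu$.  Let $B \geq 2$ be a short bound on the operator norm of
  $\lambda$.  We enlarge a primitive isotropic sublattice $L$ one rank at a time.
  The lattice $L^\perp$ is the Euclidean orthogonal complement of the primitive
  lattice $\lambda L$, so
  $$\covol(L^\perp)=\covol(\lambda L) \leq B^\rho\covol(L).$$
  Thus $\Gamma=L^\perp/L$, with the quotient norm, has covolume at most $B^\rho$.
  The form induced on $\Gamma$ has norm at most $B$.  Neither bound depends on
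  $L$.

  Suppose $\Gamma \neq 0$, and let $v$ be a shortest nonzero vector.  By
  Minkowski's theorem, $\lvert v\rvert \leq \sqrt\rho B^\rho$.  If $\epsi=-1$, or
  if $B\lvert v\rvert^2<1$, then $v$ is isotropic.  Otherwise, by Minkowski's
  second theorem, $\Gamma$ has a basis of vectors of length at most $2^{P^C}$, and
  so it has a short Gram matrix.  It is unimodular of signature zero, hence
  isotropic.  Cassels \cite{Cas} showed that an isotropic integral form in $N$
  variables, whose coefficients have absolute values summing to $h$, has a
  nontrivial zero with entries at most $(3h)^{(N-1)/2}$.  So in every case
  $\Gamma$ has a primitive isotropic vector of length at most $2^{P^{C'}}$.

  Adjoining this vector multiplies $\covol(L)$ by its length.  After $\rho/2$
  steps we have a Lagrangian for $\lambda$ of covolume at most $2^{\rho P^{C'}}$,
  and a reduced basis of it is short.

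  If $\epsi=1$ we are done.  If $\epsi=-1$, solve linear equations to extend this
  basis to a short symplectic basis $\{e_i,f_i\}$.  Where $\mu(e_i)\mu(f_i)=0$,
  choose one of the two vectors on which $\mu$ vanishes.  The remaining indices
  come in pairs $i,j$, since the Arf invariant is zero.  For each pair choose
  $e_i+e_j$ and $f_i-f_j$.
\end{proof}

We now trade short entries for moderate ones.  The first proposition is used in
even dimensions.  The group $\ZZ^r$ in it will be free on a set of generators, so
we allow the form to be degenerate.

\begin{prop} \label{prop:even}
  Let $Q$ be an $\epsi$-quadratic form on $\ZZ^r$, with $r$ and all entries
  moderate, which descends to a hyperbolic form on $K=\ZZ^r/\ker\lambda$.  Then
  there are a group $U$ of moderate rank and vectors in
  $\ZZ^r \oplus U \oplus U$ with moderate entries which project to a basis of a
  Lagrangian in $K \oplus H(U)$.
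\end{prop}
\begin{proof}
  By Lemma \ref{lem:short}, there is a short $r \times s$ matrix $M$ whose
  columns project to a basis of a Lagrangian in $K$.  Then
  $M\tr QM=S-\epsi S\tr$ for a short matrix $S$.  Expanding in binary, write
  $M=M(2)$ and $S=S(2)$, where $M(u)=\sum M_iu^i$ and $S(u)$ are matrix
  polynomials of moderate degree at most $d$, with entries in $\{0,\pm1\}$.  The
  polynomial
  $$\Psi(u,v)=M(u)\tr QM(v)-S(u)+\epsi S(v)\tr$$
  has moderate coefficients and vanishes at $(2,2)$.

  Write $\Psi(u,v)-\Psi(u,u)=(v-u)\chi(u,v)$; the coefficients of $\chi$ are
  moderate.  Write $\Psi(u,u)=(u-2)\theta(u)$.  If $\psi_i$ are the coefficients
  of $\Psi(u,u)$, then those of $\theta$ satisfy
  $\theta_i=(\theta_{i-1}-\psi_i)/2$, so they too are moderate.  Therefore
  \begin{equation} \label{eq:carry}
    \Psi=(u-2)(\theta-\chi)+(v-2)\chi,
  \end{equation}
  where $\theta$ and $\chi$ have degree less than $2d$.

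  Let $Z=(\ZZ^s)^{2d+1}$ and $U=(\ZZ^s)^{2d}$.  Define $a:Z \to \ZZ^r$ and
  $h:Z \to U$ by
  $$a(z_0,\ldots,z_{2d})=\sum_i M_iz_i, \qquad h(z)_i=z_{i+1}-2z_i.$$
  Interpret a monomial $Nu^iv^j$ as the bilinear form
  $(z,z') \mapsto z_i\tr Nz_j'$ on $Z$.  If $\Sigma$ is the form corresponding to
  $S(u)$, then \eqref{eq:carry} reads
  $$a\tr Qa=\Sigma-\epsi\Sigma\tr+h\tr c_1+c_2\tr h,$$
  where $c_1,c_2:Z \to U$ have moderate entries.  As quadratic forms, $c_2\tr h$
  and $\epsi h\tr c_2$ are equal.  So the form $Q \oplus H(U)$ vanishes on the
  image of
  $$(a,\,h,\,-c_1-\epsi c_2):Z \to \ZZ^r \oplus U \oplus U.$$
  The map $h$ is surjective.  Its kernel is a copy of $\ZZ^s$, on which $a$ is
  given by $M$.  Hence $(a,h):Z \to K \oplus U$ is split injective.  Since $Z$ has
  half the rank of $K \oplus H(U)$, the images of its basis vectors are the
  vectors we want.
\end{proof}

The second proposition is used in odd dimensions.  Put $\eta=-\epsi$, and call an
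integer matrix \emph{even} if it has the form $M+\eta M\tr$.  If the columns of
$\binom EF$ are a basis of a Lagrangian in $H(\ZZ^r)$, then $E\tr F$ is even.

\begin{prop} \label{prop:odd}
  Let $E$ and $F$ be short $r \times r$ matrices such that the columns of
  $\binom EF$ are a basis of a Lagrangian in $H(\ZZ^r)$, and suppose
  $\det E \neq 0$.  Then there are a moderate $t$ and an even matrix $A$ of size
  $r+t$, with entries in $\{0,\pm1,\pm2\}$, such that
  $(F \oplus 0_t)+A(E \oplus I_t)$ is invertible over $\ZZ$.
\end{prop}
\begin{proof}
  Let $R=FE^{-1}$ and $T=\coker E$.  Then $R\tr=\eta R$.  It is enough to find
  $A$ with
  \begin{equation} \label{eq:det}
    \det\bigl((R \oplus 0_t)+A\bigr)=\pm1/\lvert T\rvert.
  \end{equation}

  The pairing $x\tr Rx' \bmod \ZZ$ is well defined on $T$.  It is nondegenerate:
  if $Rx$ is integral, then $(x,Rx)$ lies in the Lagrangian, since that is a
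  direct summand, and so $x \in E\ZZ^r$.  If $\eta=-1$, the pairing is
  alternating.  If $\eta=1$, it is refined by $x\tr Rx \bmod 2\ZZ$, which is well
  defined because $E\tr F$ is even.

  We claim that this structure is also presented by $\Lambda^{-1}$ on
  $\coker\Lambda$, for some short even matrix $\Lambda$.  If $\eta=-1$, then $T$
  is an orthogonal sum of at most $r$ hyperbolic planes $(\ZZ/d_i)^2$, and we take
  a sum of blocks
  $\left(\begin{smallmatrix}0&d_i\\-d_i&0\end{smallmatrix}\right)$.  If $\eta=1$,
  we use Nikulin's theorem \cite[Cor.~1.10.2]{Nik}: a nondegenerate quadratic form
  on a finite group with $r$ generators is the discriminant form of a positive
  definite even lattice of rank $\rho \leq r+8$.  In a reduced basis its Gram
  matrix satisfies $\prod\Lambda_{ii} \leq 2^{\rho^2}\lvert T\rvert$, so it is
  short.

  Represent an isometry $\coker\Lambda \to T$ by an integer matrix $J$ with
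  entries between $0$ and $\lvert T\rvert$.  Then $A_0=\Lambda^{-1}-J\tr RJ$ is
  integral, even and short.  Consider
  $$\begin{pmatrix}R&I&0\\ \eta I&0&-\eta J\\ 0&-J\tr&A_0\end{pmatrix}.$$
  The upper left $2 \times 2$ block has determinant $\pm1$, and its Schur
  complement is $A_0+J\tr RJ=\Lambda^{-1}$.  So \eqref{eq:det} holds for a short
  even matrix.  Write the displayed matrix as $R'-M-\eta M\tr$, where
  $R'=R \oplus 0$ and $M=\sum_{i \leq d} 2^iM_i$ with $M_i$ having entries in
  $\{0,\pm1\}$.

  It remains to remove the large entries.  Define maps on tuples
  $z=(z_0,\ldots,z_d)$ by
  $$Nz=(z_0,z_1-2z_0,\ldots,z_d-2z_{d-1}), \qquad B_1z=\sum M_iz_i, \qquad
  B_2x=(x,0,\ldots,0).$$
  Then $\det N=1$ and $M=B_1N^{-1}B_2$.  In the matrix
  $$\begin{pmatrix}R'&-B_1&-\eta B_2\tr\\ -\eta B_1\tr&0&\eta N\tr\\
    -B_2&N&0\end{pmatrix},$$
  the lower right $2 \times 2$ block has determinant $\pm1$, and its Schur
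  complement is $R'-M-\eta M\tr$.  This matrix has the form $(R \oplus 0)+A$ with
  $A$ as required.
\end{proof}

\section{Doing surgery} \label{S:surgery}

In this section, we prove Theorem \ref{surgery}.  Call a normal map
\emph{moderate} if $W$, $X$, $f$, $b$ and $X \to \Gr$ are moderate.  By Lemma
\ref{lem:metric}, it suffices to prove the following.

\begin{thm} \label{thm:mod}
  A moderate normal map of dimension $n \geq 5$ with vanishing surgery
  obstruction is normally cobordant rel boundary to a homotopy equivalence, by a
  cobordism which is a moderate manifold with moderate ends.
\end{thm}

Throughout, $m=\lfloor n/2\rfloor$ and $\epsi=(-1)^m$.  We regard the target as a
space $X$ with a bundle, and freely replace it by a homotopy equivalent one.  All
constructions take place away from $\partial W$.

\subsection{Improving the target}

\begin{lem} \label{lem:pi1}
  There is a moderate complex $X'' \supset X$ which is moderately simply
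  connected, such that the inclusion is a homotopy equivalence and $X \to \Gr$
  extends moderately over $X''$.
\end{lem}
\begin{proof}
  Choose a spanning tree of $X$.  Each edge $e$ outside it determines a moderate
  loop $\ell_e$.  Attach a $2$-cell $d_e$ along each $\ell_e$.  The resulting
  complex is moderately simply connected, since a moderate loop is moderately
  homotopic to a product of moderately many of the $\ell_e^{\pm1}$.

  We now remove the new homology.  Each triangle $t$ of $X$, together with the
  cells $d_e$ for its edges, gives a moderate $2$-sphere $\sigma_t$.  Since
  $H_1(X)=0$, we can solve $\ell_e=\partial\sum_t c_{et}t$ in short integers.  As
  chains,
  $$\sum_t c_{et}\sigma_t=\sum_t c_{et}t-d_e.$$
  Write $c_{et}=\sum_{i \leq d} 2^ic_{eti}$ with $c_{eti} \in \{0,\pm1\}$.  Put
  $\sigma_{t,0}=\sigma_t$ and wedge on new $2$-spheres
  $\sigma_{t,1},\ldots,\sigma_{t,d}$.  Attach $3$-cells along the classes
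  $$\sigma_{t,i}-2\sigma_{t,i-1} \qquad\text{and}\qquad
  \sum_{t,i} c_{eti}\sigma_{t,i},$$
  all of which have moderate representatives.  The resulting $X''$ is still
  moderately simply connected, and the relative chain complex of $(X'',X)$ is
  acyclic.  Both spaces are simply connected, so the inclusion is a homotopy
  equivalence.

  The Grassmannian is simply connected, and $\pi_2(\Gr)=\ZZ/2$ is detected by
  $w_2$.  Extend the classifying map moderately over each $d_e$.  Inserting a
  fixed generator of $\pi_2$ if necessary, we can assume that $w_2$ vanishes on
  $\sum_t c_{et}t-d_e$.  Make the map constant on the new spheres.  Then $w_2$
  vanishes on the attaching map of every $3$-cell, and \ref{F:null} gives a
  moderate extension.
\end{proof}

From now on we assume that $X$ is moderately simply connected.

\subsection{Surgery below the middle dimension}

An element of $\pi_{j+1}(f)$ is represented by a sphere $u:S^j \to W$ together
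with an extension $\bar u:D^{j+1} \to X$ of $f \circ u$.  We call it
\emph{moderate} if $u$ and $\bar u$ are.  When $u$ is an embedding, $\bar u$ and
$b$ give a stable framing of its normal bundle $\nu$.

\begin{lem} \label{lem:handle}
  Suppose we are given moderately many moderate elements of $\pi_{j+1}(f)$, with
  $2j \leq n$, whose spheres together form a moderate embedding.  Suppose that each
  stable framing comes from a framing of $\nu$; this is automatic if $2j<n$.  Then
  the spheres have moderate framings for which the trace of the surgeries is a
  normal cobordism, all of whose data are moderate.
\end{lem}
\begin{proof}
  The bundle $\bar u^*\xi$ has a moderate trivialization by \ref{F:calc}.  Using
  $b$ and $TS^j \oplus \RR=\RR^{j+1}$, we get a moderate trivialization of
  $\nu \oplus \RR^{j+k-n}$.  The second summand defines a moderate map from $S^j$
  to the Stiefel manifold $V_{j+k-n}(\RR^k)$, which is $(n-j-1)$-connected.  The
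  hypothesis says that this map is nullhomotopic.  Choose a moderate nullhomotopy
  by \ref{F:null}.  Parallel transport along it gives a moderate framing of $\nu$,
  and a moderate homotopy from its stabilization to the given stable framing.
  Attach the handle using this framing.  The map to $X$ extends over the handle by
  $\bar u$, and $b$ extends by the homotopy.
\end{proof}

\begin{prop} \label{prop:below}
  There is a normal cobordism, with moderate data, from $f$ to an $m$-connected
  map $f':W' \to X$ such that
  \begin{enumerate}[label=(\roman*)]
  \item $W'$ is moderately simply connected;
  \item $\pi_{m+1}(f')=H_{m+1}(f')$ is generated by moderately many moderate
    elements.
  \end{enumerate}
\end{prop}
\begin{proof}
  Rather than choosing generators of homology groups, we attach a handle for every
  cell of $X$ of dimension at most $m$.  By \ref{F:tri} we can replace $X$ by a
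  simplicial mapping cylinder, so that $W$ is a subcomplex.  Let
  $X_j=W \cup X^{(j)}$.  We construct normal cobordisms $N_j$ with moderate data,
  from $W$ to a manifold $W_j$, by adding handles of index $0,1,\ldots,j$ in turn.
  The map $N_j \to X$ will be a \emph{moderate equivalence} onto $X_j$: it has a
  moderate homotopy inverse, and both homotopies are moderate.  We start with
  $N_{-1}=W \times I$.

  Turned upside down, $N_j$ is obtained from $W_j \times I$ by adding $j+1$ layers
  of handles of index at least $n+1-j$.  It follows that a moderate map to $N_j$
  from a moderate complex of dimension at most $n-j$ can be moderately homotoped
  into $W_j$, fixing the part already there.  Indeed, in each handle of the last
  layer, the projection of the image to the core has smaller dimension than the
  core.  By a volume count, it misses a ball whose radius is not small.  We push
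  radially away from the center of that ball, and repeat for each layer.

  Suppose $j<m$.  Transfer the attaching maps of the $(j+1)$-cells of $X$ to $N_j$
  and push them into $W_j$.  By Lemma \ref{lem:gp}, we can make them a moderate
  embedding.  The cells and the homotopies just used make these spheres into
  moderate elements of the relative homotopy group, and Lemma \ref{lem:handle}
  gives $N_{j+1}$.  Now $N_{j+1}$ and $X_{j+1}$ are obtained by attaching cells to
  moderately equivalent spaces along moderately homotopic maps.  So they are
  moderately equivalent, by the explicit formulas of
  \cite[Lemmas 3.6 and 3.7]{MilMT}.

  Put $N=N_m$ and $W'=W_m$.  Both $W' \to N$ and $N \to X$ are $m$-connected.  A
  moderate loop in $W'$ bounds a moderate disk in $X^{(2)} \subset X_m$, hence in
  $N$, hence in $W'$.  This proves (i).  For (ii), use the exact sequence
  $$H_{m+1}(N,W') \to H_{m+1}(X,W') \to H_{m+1}(X,N) \to 0.$$
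  The first group is zero if $n$ is odd.  If $n$ is even, it is generated by the
  cocores of the $m$-handles.  The last group is generated by the $(m+1)$-cells of
  $X$, whose attaching maps can be pushed moderately into $W'$.
\end{proof}

We now rename $f'$ as $f:W \to X$.  Write $K=\pi_{m+1}(f)$ for the surgery kernel,
and let $e_1,\ldots,e_r$ be moderate elements which generate it.  By duality, $f$
is a homotopy equivalence once $K=0$.

\subsection{Even dimensions}

Let $n=2m \geq 6$.  We recall the qualitative theory \cite[Ch.~5]{Wall},
\cite[Ch.~IV]{Bro}.  The group $K$ is free and carries an $\epsi$-quadratic form
$(\lambda,\mu)$, which is hyperbolic since the obstruction vanishes.  For an
element represented by an embedded sphere, $\mu$ is the obstruction to
destabilizing its normal framing.  Surgery on disjoint spheres representing a
basis of a Lagrangian produces a homotopy equivalence.

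\begin{lem} \label{lem:Whitney}
  Moderately many moderate spheres $S^m \to W$, whose pairwise intersection numbers
  vanish, are moderately homotopic to a moderate embedding.
\end{lem}
\begin{proof}
  Put the spheres in general position by Lemma \ref{lem:gp}(ii).  By straightening
  near moderately many points and inserting copies of a fixed kink, we can make
  the number of self-intersections of each sphere algebraically zero (even, if $m$
  is odd).  So all double points can be grouped in canceling pairs.  Straighten
  the sheets near the double points, and adjust the metric so that they meet
  orthogonally.  We perform the Whitney trick \cite[\S6]{MilH} on all pairs at
  once.

  For each pair, choose two moderate arcs in the source spheres joining the
  preimages.  If $m$ is odd and both points are self-intersections of one sphere,
  match the preimages so that the signs are opposite.  Since $m \geq 3$, Lemma
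  \ref{lem:gp} makes these arcs moderately embedded, and keeps them away from each
  other and from the other double points.  Along each arc, choose a moderate
  vector field normal to its sheet which points along the other arc at the ends.
  Pushing in this direction gives a collar for the Whitney disk.

  By Proposition \ref{prop:below}(i), the collars extend to moderate disks.  Since
  $4<n$ and $2+m<n$, we can perturb the disks rel collars so that together they
  are moderately embedded and, outside the collars, their distance from the
  spheres is not small.

  Trivialize the normal bundle of a disk by \ref{F:calc}.  Along the first arc, the
  first sheet determines an $(m-1)$-plane in this bundle.  Along the second arc,
  take the orthogonal complement of the plane determined by the second sheet.  We
  get a moderate loop of $(m-1)$-planes in $\RR^{2m-2}$.  Because the signs are
  opposite, it lifts to the oriented Grassmannian, which is simply connected.
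  Extend it moderately over the disk, and trivialize the resulting subbundle and
  its complement.

  This gives a moderate chart $D \times B_\delta^{m-1} \times B_\delta^{m-1}$
  around a slightly enlarged disk $D$, where $\delta$ is not small.  After
  straightening along the arcs $\gamma$ and $\gamma'$, the two sheets are
  $\gamma \times B_\delta \times 0$ and $\gamma' \times 0 \times B_\delta$.  For
  suitable $\delta$ these charts are disjoint and meet no other sheets.  In each of
  them we insert a rescaled copy of one fixed model of the Whitney move.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod} for even $n$]
  By Lemma \ref{lem:gp}(ii), the numbers $\lambda(e_i,e_j)$ are moderate.  So the
  pullback of the form on $K$ to $\ZZ^r$ has a matrix $Q$ with moderate entries.
  Apply Proposition \ref{prop:even} to $Q$.

  Realize the summand $H(U)$ by surgeries on trivial $(m-1)$-spheres in disjoint
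  small balls.  This adds moderately many summands $S^m \times S^m$ to $W$, which
  remains moderately simply connected.  Each basis vector of the Lagrangian is now
  a sum of moderately many moderate elements.  Since $W$ is connected and of
  moderate diameter, each is itself represented by a moderate element.  Embed the
  spheres using Lemma \ref{lem:Whitney}, and do surgery on them using Lemma
  \ref{lem:handle}.
\end{proof}

\subsection{Odd dimensions}

Let $n=2m+1 \geq 5$.  By Lemmas \ref{lem:gp} and \ref{lem:handle}, we can
represent $e_1,\ldots,e_r$ by a moderate framed embedding.  Let $W_0$ be the
complement of a moderate tubular neighborhood.  The longitudes $l_i$ and meridians
$m_i$ of the tubes define elements of $H_{m+1}(f|_{W_0})$, and they generate this
group.  Let $G \subset \ZZ^r \oplus \ZZ^r$ be the group of relations among them,
with the longitudes listed first.  We recall the following from
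\cite[Ch.~6]{Wall}.
\begin{enumerate}[label=(W\arabic*)]
\item $G$ is a Lagrangian in $H(\ZZ^r)$.  Write a basis for it as the columns of
  $\binom EF$.  Then $K=\coker E$.
\item \label{W:surg} After surgery on the spheres indexed by a set $I$, the map is
  still $m$-connected.  Its kernel is the quotient of $\ZZ^{2r}/G$ by the $l_i$
  with $i \in I$ and the $m_i$ with $i \notin I$.  In particular, after surgery on
  all the spheres, the kernel is $\coker F$.
\item Adding a trivial sphere replaces $(E,F)$ by $(E \oplus 1,F \oplus 0)$.
\item \label{W:reg} Change the framed embedding by a regular homotopy, and let
  $M_{ij}$ count with signs the times that sphere $i$ is pushed through sphere
  $j$.  With suitable sign conventions, this replaces $F$ by
  $F+(M-\epsi M\tr)E$.
\end{enumerate}
The mapping cone of $f|_{W_0}$ has a moderate triangulation, in which the $l_i$ and
$m_i$ are moderate cycles.  So we can take $E$ and $F$ to be short.

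\begin{proof}[Proof of Theorem \ref{thm:mod} for odd $n$]
  We use two rounds of surgery.  The first makes $K$ finite.  Choose $I$ so that
  the $e_i$, $i \in I$, form a basis of $K \otimes \QQ$, and do surgery on these
  spheres.  Suppose $(x,y) \in G$, where $x$ is supported in $I$ and $y$ is
  supported outside $I$.  Then $x$ is a relation among the chosen $e_i$, so $x=0$.
  Since $G$ is isotropic, $y$ is orthogonal to $E\QQ^r$.  That subspace projects
  onto the coordinates outside $I$, so $y=0$.  By \ref{W:surg}, the new kernel is
  finite.  It is generated by the remaining longitudes and meridians, which are
  moderate elements.

  We may thus assume that $\det E \neq 0$.  Apply Proposition \ref{prop:odd}, and
  add $t$ trivial spheres.  Write $A=M-\epsi M\tr$, where $M$ has bounded entries.
  We realize $M$ by moderately many simultaneous finger moves.

  For each required crossing, choose a moderate arc from sphere $i$ to sphere $j$,
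  normal to both at its ends.  By Lemma \ref{lem:gp}, the arcs can be made
  moderately embedded, and kept away from each other and, except at their ends,
  from the spheres.  Choose a moderate chart around each arc, slightly extended, in
  which the straightened sheets are $0 \times B_\delta^m \times 0$ and
  $1 \times 0 \times B_\delta^m$.  The space of $m$-frames in $\RR^{2m}$ is
  connected, so we can prescribe the orientations of both sheets in this chart, and
  hence the sign of the crossing.  Insert a rescaled copy of a fixed model which
  pushes the first sheet along the arc and through the second, and carry the
  framing along by parallel transport.

  The new framed embedding is moderate.  By \ref{W:reg} and \ref{W:surg}, surgery
  on it kills the kernel.
\end{proof}

\section{An exponential example} \label{S:example}

Filling by a disk can be far more expensive than filling by an arbitrary manifold.
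Here we give spheres which bound manifolds of linear volume, but no disks of less
than exponential volume.  This proves the second half of Theorem \ref{disk}.

\begin{thm} \label{thm:lower}
  Let $n=8j-1$.  For every $s \geq 1$ there is a Riemannian $S^n$ with
  $\geo \leq 1$ and volume at most $Cs$, with the following property.  Every
  oriented manifold $D$ bounded by it, with $\geo(D) \leq \beta$ and $p_j(D)=0$ in
  real cohomology, satisfies
  $$\vol D \geq c(n,\beta)9^s-Cs.$$
\end{thm}
\begin{proof}
  We use three vector bundles of rank $4j$ over $S^{4j}$.  The first two, $\tau_+$
  and $\tau_-$, are $\pm2$ times the tangent bundle in $\pi_{4j-1}(SO(4j))$.  They
  are stably trivial and have Euler numbers $\pm4$.  The third, $\zeta$, has Euler
  number $0$ and $p_j(\zeta)=a \neq 0$.  It exists because the Euler class and
  $p_j$ are independent on $\pi_{4j-1}(SO(4j)) \otimes \QQ$.

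  Let $W_s$ be the linear plumbing of the disk bundles
  $$\underbrace{\tau_+,\ldots,\tau_+}_{s},\ \zeta,\
  \underbrace{\tau_-,\ldots,\tau_-}_{s+1}.$$
  Let $\Delta_i$ be the determinant of the $i \times i$ tridiagonal matrix with $4$
  on the diagonal and $1$ next to it.  Then $\Delta_0=1$, $\Delta_1=4$ and
  $\Delta_{i+1}=4\Delta_i-\Delta_{i-1}$.  Hence $\Delta_i \geq 3^i$ and
  $\Delta_i^2-\Delta_{i-1}\Delta_{i+1}=1$.  Expanding the intersection matrix $Q$
  of $W_s$ along the row of $\zeta$, we find
  $$\det Q=\pm(\Delta_s^2-\Delta_{s-1}\Delta_{s+1})=\pm1.$$
  So $\partial W_s$ is a homotopy sphere.  The class $p_j(W_s)$ takes the value $a$
  on the zero section of $\zeta$ and vanishes on the other zero sections.
  Therefore
  $$p_j^2[W_s,\partial W_s]=a^2(Q^{-1})_{\zeta\zeta}=\pm a^2\Delta_s\Delta_{s+1}.$$

  Let $W$ be the boundary connected sum of $\lvert\Theta_n\rvert$ copies of $W_s$,
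  where $\Theta_n$ is the finite group of homotopy spheres \cite{KM}.  Then
  $\partial W$ is diffeomorphic to $S^n$.  The manifold $W$ is assembled from
  $O(s)$ pieces, taken from a fixed finite list and glued in finitely many fixed
  ways.  So it has a metric with $\geo \leq 1$ and volume $O(s)$.  Our sphere is
  $\partial W$ with the induced metric.

  Given $D$, let $Z=W \cup D$.  Since the two pieces meet in a sphere and
  $p_j(D)=0$, we have $p_j^2[Z]=p_j^2[W,\partial W]$, which is at least $9^s$ in
  absolute value.  On the other hand, by Chern--Weil theory,
  $\lvert p_j^2[Z]\rvert \leq C(n,\beta)(\vol W+\vol D)$.
\end{proof}

\begin{cor}
  In each dimension $8j$, there are closed smooth manifolds which have PL
  triangulations with $O(s)$ simplices, but whose complexity and Pontryagin number
  $\lvert p_j^2\rvert$ are at least $c9^s$.
\end{cor}
\begin{proof}
  Take $Z=W \cup D^{8j}$.  Triangulate $W$ with $O(s)$ simplices and cone off the
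  boundary.
\end{proof}

\section{Filling spheres by disks} \label{S:disk}

It remains to prove the first half of Theorem \ref{disk}.  For a Riemannian sphere
$L$, let $\Phi(L)$ be the infimal constant such that every exact form $\omega$ of
degree divisible by $4$ has a primitive $\alpha$ with
$\lVert\alpha\rVert_\infty \leq \Phi(L)\lVert\omega\rVert_\infty$.

\begin{thm} \label{thm:Phi}
  Let $n \geq 4$, and let $L$ be a Riemannian $S^n$ with $\geo \leq 1$ and volume
  $V$.  Then $L$ bounds a disk with $\geo \leq \beta(n)$ and volume at most
  $(2+V+\Phi(L))^{C(n)}$.
\end{thm}

To deduce Theorem \ref{disk}, note that $\Phi(L) \leq e^{CV}$.  Indeed, smooth the
metric as in Lemma \ref{lem:metric} and cover $L$ by $O(V)$ convex balls with
bounded overlap.  The \v{C}ech--de Rham construction reduces finding a primitive,
at the cost of a constant factor, to solving $\delta x=y$ in the cochains of the
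nerve.  The matrix of $\delta$ has $O(V)$ rows, each with boundedly many nonzero
entries $\pm1$.  By Hadamard's inequality its minors are at most $e^{CV}$, and
Cramer's rule gives the bound.

To prove Theorem \ref{thm:Phi} we need a moderate normal map.  For this we use the
following case of Manin's shadowing principle \cite[Thm.~4--1]{Man}.

\begin{thm*}
  Let $Y$ be a simply connected compact manifold with real minimal model
  $m_Y:\mathcal M \to \Omega^*Y$, and let $(K,A)$ be a simplicial pair with the
  standard metric.  Let $h:K \to Y$ be $\Lambda$-Lipschitz on $A$.  Suppose
  $\varphi:\mathcal M \to \Omega^*K$ agrees with $h^*m_Y$ on $A$, is homotopic to
  it rel $A$, and sends the generators of each degree $i$ to forms of norm at most
  $\Lambda^i$.  Then $h$ is homotopic rel $A$ to a $C(\Lambda+1)$-Lipschitz map,
  where $C$ depends only on the model and on $\dim K$.
\end{thm*}

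\begin{proof}[Proof of Theorem \ref{thm:Phi}]
  Put $P=2+V+\Phi(L)$, and give $L$ the moderate metric from Lemma
  \ref{lem:metric}.

  \emph{Step 1: $L$ has a moderate stable framing.}  A moderate embedding of $L$
  gives a moderate map $\gamma:L \to \Gr$ classifying its stable tangent bundle.  We
  take $k$ large enough that, through degree $n+2$, the minimal model of $\Gr$ is
  the polynomial ring on the Pontryagin classes $p_i$.  Choose any Lipschitz
  homotopy $h:L \times [0,1] \to \Gr$ from a constant map to $\gamma$.

  For $4i \leq n$, the form $\gamma^*p_i$ is exact, so by the definition of $\Phi$
  it has a moderate primitive $\alpha_i$.  If $4i=n+1$, modify $h$ by an element of
  $\pi_{n+1}(\Gr)$ so that $\int h^*p_i$ is bounded.  In that case let $\alpha_i$ be
  the multiple of the volume form of $L$ which has this integral.  Define
  $\varphi(p_i)=d(t\alpha_i)$.

  The forms $\varphi(p_i)$ and $h^*p_i$ agree on $L \times \{0,1\}$.  Their
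  difference is exact rel boundary, because the only relative cohomology in these
  degrees is in degree $n+1$, where we have matched the integrals.  So the shadowing
  principle gives a moderate nullhomotopy of $\gamma$.  Parallel transport along it
  gives the framing.

  \emph{Step 2: $L$ bounds a moderate framed manifold.}  The framed cobordism class
  of $L$ lies in the image of the $J$-homomorphism, which is finite.  We can make it
  zero by changing the framing in a small ball by one of finitely many fixed maps
  $S^n \to SO$.  For $N$ large in terms of $n$, we now have a moderate embedding
  $L \subset S^{N-1}$ with a moderate normal framing.  Its Pontryagin--Thom map
  $S^{N-1} \to S^{N-1-n}$ is moderate and nullhomotopic.  By \ref{F:null}, it
  extends moderately over $D^N$, and we can make the extension a product near the
  boundary.  After applying Lemma \ref{lem:gp}(iv), the preimage of a point is a
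  moderate manifold $W$ with a moderate stable framing and $\partial W=L$.
  Collapsing the complement of a collar gives a moderate normal map from $W$ to the
  cone on $L$.

  \emph{Step 3: the obstruction can be made to vanish.}  The surgery obstruction
  $\theta$ is an eighth of the signature, an Arf invariant, or zero.  It is moderate
  because the Betti numbers of $W$ are.  Since $L$ is diffeomorphic to $S^n$, it is
  also the obstruction of the closed almost framed manifold $W \cup D^{n+1}$.  The
  obstructions of closed almost framed $(n+1)$-manifolds form a cyclic group; fix a
  manifold $M_0$ realizing a generator.  Take the boundary connected sum of $W$ with
  moderately many copies of $\pm M_0$ minus a disk, chosen to cancel $\theta$.  The
  new boundary is a connected sum of $L$ with round spheres, and is moderately
  diffeomorphic to $L$.

  \emph{Step 4: surgery.}  Theorem \ref{thm:mod} now gives a moderate contractible
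  manifold $D$ whose boundary is moderately diffeomorphic to $L$.  A compact
  contractible manifold of dimension at least $5$ whose boundary is diffeomorphic to
  a sphere is diffeomorphic to a disk \cite[\S9]{MilH}.  Finally, Lemma
  \ref{lem:metric}(iii) gives $D$ a metric of moderate volume, with
  $\geo \leq \beta(n)$, whose boundary is isometric to $L$.
\end{proof}

\end{document}
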